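\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Infinitely many solutions in low dimensions]{The Brezis--Nirenberg problem in low dimensions: boundary blow-up and infinitely many sign-changing solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\Delta u+a(x)u=|u|^{2^*-2}u$ with Dirichlet condition on an arbitrary bounded smooth domain $\Omega\subset\R^n$, the operator $\Delta+a$ being coercive. For $n=3,4,5$ we prove that if there is a minimizing solution, then there are infinitely many sign-changing solutions, and their energy is unbounded. In particular, in dimensions $4$ and $5$ the Brezis--Nirenberg problem has infinitely many solutions on every domain and for every $\lambda\in(0,\lambda_1)$. The minimizing solution can be replaced by any nondegenerate positive solution, and the results hold in all dimensions when $a$ vanishes near $\partial\Omega$. The solutions converge to a positive solution inside $\Omega$, while an unbounded number of negative bubbles accumulate on the boundary. No assumption is made on the symmetry, the curvature or the topology of the domain.
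\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $\Omega\subset\R^n$, $n\ge3$, is a bounded smooth domain, $\Delta=-\operatorname{div}\nabla$, $2^*=\frac{2n}{n-2}$, and $H$ is the completion of $C_c^\infty(\Omega)$ for the norm $\|\nabla u\|_2$. We are given $a\in C^1(\overline\Omega)$ such that $\Delta+a$ is coercive, so that $\|u\|^2:=\int_\Omega(|\nabla u|^2+au^2)$ defines an equivalent norm. The solutions of
\begin{equation}\label{P}
\Delta u+a(x)u=|u|^{2^*-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
\end{equation}
are the critical points of $E(u)=\frac12\|u\|^2-\frac1{2^*}\int_\Omega|u|^{2^*}$. Let $K(n,0)$ be the best constant in the inequality $\|u\|_{2^*}^2\le K(n,0)\|\nabla u\|_2^2$, and set
\[
\mu_a(\Omega)=\inf_{u\in H\setminus\{0\}}\frac{\|u\|^2}{\|u\|_{2^*}^2},\qquad \beta=\frac1nK(n,0)^{-n/2}.
\]
The infimum is achieved if and only if $\mu_a(\Omega)<1/K(n,0)$. For $n\ge4$ this means that $a$ is negative somewhere (Brezis--Nirenberg \cite{BN}), and for $n=3$ that the mass of $\Delta+a$ is positive somewhere (Druet \cite{Dr}). Positive solutions that achieve $\mu_a(\Omega)$ are called \emph{ground states}. Mazumdar \cite{Ma} approximated \eqref{P} by Hardy--Sobolev equations, and showed that their solutions of minimal energy either converge to a ground state or form a single bubble. The lowest energy level is thus well understood. Our subject is what lies above it.

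\medskip\noindent Take $a\equiv-\lambda<0$. For $n\ge7$, Devillanova--Solimini \cite{DS1} proved that subcritical approximations with bounded energy do not blow up, and deduced that \eqref{P} has infinitely many solutions. Schechter--Zou \cite{SZ} showed that infinitely many of them change sign. This compactness argument does not extend to lower dimensions. There, the results in the literature for general domains give finitely many solutions: see Cerami--Solimini--Struwe \cite{CSS}, Devillanova--Solimini \cite{DS2} and Clapp--Weth \cite{CW}. Infinitely many solutions were obtained with the help of symmetries, by Fortunato--Jannelli \cite{FJ} for $n\ge4$ and by Sun--Wei--Yang \cite{SWY} in the ball of $\R^3$. On the other hand, for $4\le n\le 6$ and $\lambda$ small the ball carries no radial sign-changing solution (Atkinson--Brezis--Peletier \cite{ABP}). We prove that in low dimensions the condition that gives a ground state already gives infinitely many solutions.

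\begin{theorem}\label{th:1}
Let $n\in\{3,4,5\}$, let $\Omega\subset\R^n$ be any bounded smooth domain, and let $a\in C^1(\overline\Omega)$ be such that $\Delta+a$ is coercive. If $\mu_a(\Omega)$ is achieved, then \eqref{P} has a sequence of sign-changing solutions $(u_i)$ with $E(u_i)\to+\infty$.
\end{theorem}

\begin{corollary}
Let $n=4$ or $5$. For every bounded smooth domain $\Omega\subset\R^n$ and every $\lambda\in(0,\lambda_1(\Omega))$, the equation $\Delta u=\lambda u+|u|^{2^*-2}u$ has infinitely many sign-changing solutions in $H$.
\end{corollary}

Theorem \ref{th:1} follows from the next statement, which also describes the solutions.

\begin{theorem}\label{th:2}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded smooth domain, and let $a\in C^1(\overline\Omega)$ be such that $\Delta+a$ is coercive. Assume that
\[
n\le5\qquad\text{or}\qquad a\equiv0\ \text{ in a neighbourhood of }\partial\Omega .
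\]
Let $\M$ be one of the following sets:
\begin{enumerate}
\item the set of all ground states, assuming that $\mu_a(\Omega)<1/K(n,0)$;
\item a single nondegenerate positive solution of \eqref{P}.
\end{enumerate}
Then there exist $u_0\in\M$, integers $j_i\to+\infty$ and sign-changing solutions $u_i$ of \eqref{P} such that $u_i^+\to u_0$ in $H$, $u_i\to u_0$ in $C^1_{loc}(\Omega)$, and
\[
E(u_i)=E(u_0)+j_i\beta+e_i\qquad\text{with }0<e_i\to0 .
\]
\end{theorem}

In case (1) no nondegeneracy is assumed. Case (2) applies to the pure critical equation $a\equiv0$ in every dimension, whether or not $\Omega$ is contractible. The negative parts of the $u_i$ blow up at the boundary only, and their positive parts stay bounded. This should be compared with the compactness theorems of Cheikh Ali--Premoselli \cite{CP}, at the lowest sign-changing level, and of Premoselli--V\'etois \cite{PV}, for solutions bounded on one side in dimensions $n\ge7$. Our method does not reach the case $n=6$ with $a$ a negative constant, nor non-coercive operators.

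\smallskip\noindent The proof starts from the functions ``$u_0$ minus $k$ bubbles'', which are critical points at infinity at the level $E(u_0)+k\beta$. When $k$ is large, the mutual attraction of the bubbles allows one to push the whole family below this level after crossing a very low barrier. This suggests a critical point slightly above it. There are two difficulties. First, the family may carry no topology, for instance when $\Omega$ is a ball. We therefore switch off the negative nonlinearity outside a collar of $\partial\Omega$, so that the bubbles see the topology of $\partial\Omega$. We then show, by moving spheres, that $u_0$ pushes them towards the boundary, so the modification is never active. Second, the min-max has to be confined near $u_0$, uniformly in $k$. For this we prove an energy expansion whose remainder has a sign, and which holds without any bound on the number of bubbles.

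\smallskip\noindent The use of many bubbles to lower the energy, and the inequality behind Lemma \ref{lem:test}, are due to Bahri--Coron \cite{BC}. Taking the number of bubbles as the large parameter is an idea of Wei--Yan \cite{WY}. Rings of negative bubbles were attached to a positive solution, in symmetric settings, by del Pino--Musso--Pacard--Pistoia \cite{DMPP} in $\R^n$ and by Guo--Li--Pistoia--Yan \cite{GLPY} in an annulus; these are the closest constructions to ours. Our local analysis adapts arguments of Schoen, Chen--Lin \cite{CL}, Li--Zhang \cite{LZ} and Li--Nguyen \cite{LN} in the interior, and of de Figueiredo--Lions--Nussbaum \cite{FLN} and Han \cite{Han} at the boundary.

\medskip\noindent Section \ref{sec:set} introduces the modified problem. Section \ref{sec:pre} shows that its solutions are positive away from the boundary. Their bubbles are described in Section \ref{sec:I} and their energy is computed in Section \ref{sec:II}. Section \ref{sec:test} contains the test functions and a matching lower bound. Theorem \ref{th:2} is proved in Section \ref{sec:proof}.

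\section{Positive solutions and a modified problem}\label{sec:set}

We write $p=2^*-1$, $\kappa=\frac{n-2}2$, $u^\pm=\max(\pm u,0)$, $d(x)=d(x,\partial\Omega)$ and $\Omega_t=\{x\in\Omega:d(x)<t\}$. Homology has coefficients in $\mathbb Z_2$. The bubbles are
\[
U_{\xi,\mu}(x)=\alpha_n\Big(\frac{\mu}{\mu^2+|x-\xi|^2}\Big)^{\kappa},\qquad \alpha_n=(n(n-2))^{\kappa/2},\qquad U=U_{0,1}.
\]
They are the only positive solutions of $\Delta U=U^p$ in $\R^n$ \cite{CGS}, and $\int U^{2^*}=n\beta$. The bounded solutions of $\Delta w=pU^{p-1}w$ are spanned by the derivatives of $U_{\xi,\mu}$ in $(\xi,\mu)$. Hence such a $w$ vanishes if $w(0)=0$ and $\nabla w(0)=0$.

We denote by $G$ the Dirichlet Green's function of $\Delta+a$, and also the corresponding operator. It satisfies (Zhao \cite{Zh}, Ancona \cite{An})
\begin{equation}\label{green}
G(x,y)\asymp\frac{d(x)d(y)}{|x-y|^{n-2}\,(|x-y|+d(x))^2}.
\end{equation}

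The set $\M$ is compact in $C^1(\overline\Omega)$, and $E$ takes a constant value $c_0$ on it. Fix $T>1+\sup_\M\|u_0\|_\infty$. Let $f$ be a bounded nondecreasing function, smooth on $(0,\infty)$ and constant near $+\infty$, with $f(s)=(s^+)^p$ for $s\le T$. Set
\[
F(s)=\int_0^sf,\qquad I(u)=\frac12\|u\|^2-\int_\Omega F(u).
\]
We use the reduction of Amann--Zehnder \cite{AZ}. Let $Y$ be the sum of the eigenspaces of $\Delta+a$ with eigenvalues at most $2\sup f'$, and let $\Pi$ be the orthogonal projection onto $Y$. For $y\in Y$, the functional $I$ is uniformly convex on $y+Y^\perp$. Let $u_y$ be its minimizer there, and let $\phi(y)=I(u_y)$. Then $y\mapsto u_y$ is continuous into $C^1(\overline\Omega)$, the $L^2$-gradient of $\phi$ is $\nabla\phi(y)=(\Delta+a)u_y-f(u_y)\in Y$, and
\begin{equation}\label{convex}
I(u)\ge\phi(\Pi u)+\tfrac14\|u-u_{\Pi u}\|^2\qquad\text{for all }u\in H .
\end{equation}
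We set $Y_0=\Pi\M$. Note that $u_{\Pi u_0}=u_0$ for $u_0\in\M$.

\begin{lemma}\label{lem:red}
There is a bounded open neighbourhood $O$ of $Y_0$ in $Y$ with the following properties, where $O^-=\{y\in O:\phi(y)<c_0\}$.
\begin{enumerate}
\item For $y\in\overline O$ we have $cd\le u_y\le Cd$ and $u_y<T$.
\item $\nabla\phi\neq0$ on $\overline O\setminus Y_0$, and $|\phi-c_0|\le C|\nabla\phi|^{1+\gamma}$ on $O$ for some $\gamma>0$.
\item There is a nonzero class $\alpha\in H_*(O,O^-)$ that is represented by relative cycles contained in $O^-\cup Y_0$ and arbitrarily close to $Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from Hopf's lemma and continuity.

For $u_0\in\M$, the map $w\mapsto(u_0+w)^p=u_0^p(1+w/u_0)^p$ is analytic from a neighbourhood of $0$ in $C^1(\overline\Omega)\cap H$ into $L^\infty$. The implicit function theorem applied to $u=y+(1-\Pi)Gf(u)$ shows that $\phi$ is analytic near $Y_0$. The inequality in (2) is then \L ojasiewicz's inequality. It implies that critical points of $\phi$ near $Y_0$ give positive solutions of energy $c_0$ close to $\M$. These belong to $\M$, which proves (2).

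For a nondegenerate solution, (3) follows from the Morse lemma. For ground states, fix $u_0\in\M$ and consider the path $s\mapsto s\Pi u_0$, $|s-1|\le\eps$. A positive function $u<T$ with $I(u)<c_0$ has $I'(u)u\ne0$. For $s\neq1$, the segment from $su_0$ to $u_{s\Pi u_0}$ consists of such functions, by convexity. So the function $y\mapsto I'(u_y)u_y$, which does not vanish on $O^-$, has the sign of $1-s$ along the path. The end points therefore lie in different components of $O^-$, and the path defines $\alpha$.
\end{proof}

Fix $r_0$ such that $d$ is smooth on $\overline{\Omega_{4r_0}}$. By Hopf's lemma we can fix $t\in(0,r_0/2)$ such that
\begin{equation}\label{t}
\nabla u_0\cdot\nabla d>2\kappa u_0/r_0\quad\text{on }\overline{\Omega_{2t}}\ \text{ for all }u_0\in\M,
\end{equation}
and such that $a=0$ in $\Omega_{2t}$ if $n\ge6$. We define
\[
\E(u)=I(u)-\frac1{2^*}\int_{\Omega_t}(u^-)^{2^*},\qquad \varrho(u)=\min_{u_0\in\M}\|f(u)-u_0^p\|_2 .
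\]
We say that $u\in H$ is a \emph{$\delta$-solution} if $\varrho(u)\le\delta$ and
\begin{equation}\label{Pg}
\Delta u+au=f(u)+g-\mathbf 1_{\Omega_t}(u^-)^p
\end{equation}
for some $g$ such that $\|g\|_\infty\le\delta$ and $g=0$ on $\{u\le0\}$. By standard regularity theory $u\in C^1(\overline\Omega)$. No bound on $\|u\|$ is assumed.

\section{Preliminary Blow-up Analysis}\label{sec:pre}

In Sections \ref{sec:pre} to \ref{sec:II}, $u$ is a $\delta$-solution with $\delta$ small. Constants do not depend on $u$ or $\delta$, and $o(1)$ tends to $0$ with $\delta$, uniformly in $u$. We fix $q\in(1,\frac n{n-1})$ and set
\[
v=u^-,\quad \nu=\mathbf 1_{\Omega_t}v^p,\quad \Phi=G\nu,\quad h=G(f(u)+g),\quad A=\int_\Omega\nu(x)d(x)\,dx .
\]
Thus $u=h-\Phi$, and $\Delta v+av=\nu$ on $\{v>0\}$. Since $f$ is bounded, there is $u_0\in\M$ such that $h-u_0=o(1)$ in $C^1(\overline\Omega)$ and $u-u_0=o(1)$ in measure. Hence $\Phi=o(1)$ in measure. By \eqref{green}, $\Phi\ge cAd$ and $\|\Phi\|_q\le CA$. It follows that
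\begin{equation}\label{basic}
A+\|u-u_0\|_q+|\{u\le0\}|=o(1),\qquad u<T,\qquad \Phi-Cd\le v\le\Phi .
\end{equation}
For $x\in\overline\Omega$ and $0<r\le\operatorname{diam}\Omega$ we define
\[
m(x,r)=r^{-n}\int_{B_x(r)\cap\Omega}\Phi,\qquad
P(x,r)=\sup_{x'\in B_x(r)\cap\Omega}\int_{B_x(r)\cap\Omega}\frac{\Phi(y)\,dy}{|x'-y|^{n-2}} .
\]
The quantity $P$ serves only to control the errors produced by $a$ in $\Omega_{2t}$. \emph{When $n\ge6$ there are no such errors, and $P$ is to be replaced by $0$ in what follows.}

\begin{lemma}\label{lem:avg}
For $r\le R$ we have
\begin{gather}
\Phi(x')\ge c\,\frac{d(x')}{d(x)+r}\,m(x,r)\quad\text{for }x'\in B_x(r)\cap\Omega,\label{low}\\
m(x,r)\le C\Big(\frac Rr\Big)^{n-2}\frac{d(x)+R}{d(x)+r}\,m(x,R),\label{doub}\\
P(x,R)\le C\big(R^4m(x,R)\big)^{1/5},\label{P1}\\
P(x,R)\le CR\,m(x,R)^{1/3}\quad\text{if }R\le d(x)/2.\label{P2}
\end{gather}
\end{lemma}

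\begin{proof}
Integrating \eqref{green} over $B_x(r)\cap\Omega$ gives
\begin{equation}\label{mform}
m(x,r)\asymp\int_\Omega\frac{(d(x)+r)\,d(y)\,\nu(y)\,dy}{(|x-y|+r)^{n-2}(|x-y|+d(x)+r)^2},
\end{equation}
and \eqref{low} and \eqref{doub} follow.

We claim that $m(x,r)\le Cr^{-\kappa}$. This is clear if $r\ge t$. If $r<t$ and $x\in\overline{\Omega_t}$, then $B_x(r)\cap\Omega_t$ contains a ball $B$ of radius $cr$ on which $d\ge c(d(x)+r)$. Either $v$ vanishes somewhere in $B$, or it is a positive solution of $\Delta v=(v^{p-1}-a)v$ in $B$, and then $\inf_B(v^{p-1}-a)\le\lambda_1(B)$. In both cases $\inf_B\Phi\le Cr^{-\kappa}$, and \eqref{low} gives the claim. If $x\notin\overline{\Omega_t}$, then \eqref{mform} gives $m(x,r)\le Cm(x'',r)$, where $x''$ is a nearest point of $\overline{\Omega_t}$. The claim is proved.

Let $n\le5$. For $x'\in B_x(R)\cap\Omega$ and $r\le2R$, the claim and \eqref{doub} give
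\[
r^2m(x',r)\le C\min\big(r^{1/2},\,R^4r^{-2}m(x,R)\big).
\]
If $R\le d(x)/2$, then $R^4r^{-2}$ can be replaced by $R^3r^{-1}$. Summing over dyadic values of $r$ yields \eqref{P1} and \eqref{P2}.
\end{proof}

Given a sphere $\partial B_z(\lambda)$, we denote by $x^\lambda$ the inverse of $x$ in that sphere, and we write
\[
w_\lambda(x)=\Big(\frac\lambda{|x-z|}\Big)^{n-2}w(x^\lambda),\quad a_\lambda(x)=\Big(\frac\lambda{|x-z|}\Big)^{4}a(x^\lambda),\quad \ell(x)=\lambda-|x-z| .
\]
The quantity $|x-z|^\kappa(w_\lambda-w)(x)$ is the increment of $|\cdot-z|^\kappa w$ from $x$ to $x^\lambda$. So if $w$ is $C^1$, then $(w_\lambda-w)/\ell$ is continuous in $(\lambda,x)$ up to the sphere. On the sphere it is a positive multiple of the radial derivative of $|\cdot-z|^\kappa w$.

\begin{lemma}\label{lem:max}
Let $\Sigma\subset B_z(\lambda)$ be open, and let $b$ be such that $\|b\|_\infty(\operatorname{diam}\Sigma)^2$ is small. Let $w\in C^1(\overline\Sigma)$ be such that $w/\ell$ is bounded, $w\ge0$ on $\partial\Sigma$, and $(\Delta+b)w\ge-\ell\psi$ in $\Sigma$, with $\psi\ge0$. Then
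\[
w\ge-C\ell\,\sup_{x\in\Sigma}\int_\Sigma|x-y|^{2-n}\psi(y)\,dy\qquad\text{in }\Sigma.
\]
\end{lemma}

\begin{proof}
The function $w^-$, extended by $0$, satisfies $\Delta w^-\le(|b|w^-+\ell\psi)\mathbf 1_\Sigma$ in $B=B_z(\lambda)$. The Green's function of $\Delta$ in $B$ satisfies $G_B(x,y)\ell(y)\le C\ell(x)|x-y|^{2-n}$. Hence $S=\sup w^-/\ell$ is at most $C\|b\|_\infty(\operatorname{diam}\Sigma)^2S$ plus $C$ times the supremum in the statement. The first term is absorbed.
\end{proof}

The main result of this section says that the cut-off $\mathbf 1_{\Omega_t}$ is not active.

\begin{proposition}\label{prop:barrier}
Let $\tau\in(0,t/2)$. If $\delta$ is small enough, then $u>0$ in $\Omega\setminus\Omega_{2\tau}$. Moreover $u-u_0=o(1)$ in $C^1(\Omega\setminus\Omega_{2\tau})$.
\end{proposition}

\begin{proof}
Since $A=o(1)$, the function $\Phi$ is $o(1)$ in $C^1$ at any fixed distance from $\supp\nu$. It is therefore enough to prove that $d<\tau$ on $\supp\nu$. Suppose not. Let $x_*$ maximize $d$ on $\supp\nu$, so that $\tau\le d(x_*)\le t$ and $u(x_*)\le0$.

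\step1 We choose a family of spheres. Let $z_0=x_*+r_0\nabla d(x_*)$. Fix $\rho\ll\tau$ and then $\sigma\ll\rho^2$, both independent of $\delta$. We consider
\[
|z-z_0|\le\sigma,\qquad|\lambda-r_0|\le2\sigma,\qquad\Sigma=B_z(\lambda)\cap B_{x_*}(\rho).
\]
The open ball of radius $2r_0$ centred at $x_*+2r_0\nabla d(x_*)$ lies in $\{d>d(x_*)\}$, so it does not meet $\supp\nu$. Consequently
\begin{equation}\label{cap}
\supp\nu\cap B_z(\lambda+\sigma)\subset B_{x_*}(C\sqrt\sigma)\subset B_{x_*}(\rho/2),
\end{equation}
and $\nu=0$ in $\Sigma$ when $\lambda=r_0-2\sigma$. In $B_{x_*}(4\rho)$ the rays issued from $z$ have direction $-\nabla d+O(\rho)$. Hence $d(x^\lambda)\le d(x)$ for $x\in\Sigma$, and \eqref{t} gives $h-h_\lambda\ge2c_1\ell$ in $\Sigma$ for some fixed $c_1>0$.

\step2 Set $\nu^\lambda(x)=\mathbf 1_{\Omega_t}(x^\lambda)v_\lambda(x)^p$. We claim that
\begin{equation}\label{impl}
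\nu\le\nu^\lambda\ \text{ in }\Sigma\quad\Longrightarrow\quad u-u_\lambda\ge c_1\ell\ \text{ in }\Sigma .
\end{equation}
Let $W=\Phi_\lambda-\Phi$. Since $|a-a_\lambda|\le C\ell$, we have
\[
(\Delta+a_\lambda)W=\nu^\lambda-\nu+(a-a_\lambda)\Phi\ge-C\ell\Phi .
\]
On $\partial B_z(\lambda)$ we have $W=0$. Let $x$ be any other point of $\partial\Sigma$. By \eqref{cap}, $\Phi=o(1)$ in $C^1(B_x(\sigma/2))$. If $x^\lambda$ lies in this ball, then $|W(x)|\le o(1)\ell(x)$. Otherwise $\ell(x)\ge c\sigma$, and $W(x)\ge-\Phi(x)\ge-o(1)\ell(x)$. We apply Lemma \ref{lem:max} to $W+o(1)\ell$, noting that $\Delta\ell\ge0$ and that $P(x_*,\rho)=o(1)$ by \eqref{P1}. We get $W\ge-o(1)\ell$ in $\Sigma$. Since $u-u_\lambda=h-h_\lambda+W$, this proves \eqref{impl}.

\step3 Conversely, $u\ge u_\lambda$ implies $v\le v_\lambda$, and hence $\nu\le\nu^\lambda$. The hypothesis of \eqref{impl} holds for $\lambda=r_0-2\sigma$. By continuity of $(u-u_\lambda)/\ell$, its conclusion holds for all $\lambda\le r_0+2\sigma$. Thus $|\cdot-z|^\kappa u$ decreases strictly along the ray from $z$ through $x_*$, and $u<0$ on the segment of length $\sigma$ that follows $x_*$. As $z$ varies, these segments fill a cone whose volume is bounded below independently of $\delta$. This contradicts \eqref{basic}.
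\end{proof}

From now on $\nu=v^p$, and $d=o(1)$ on $\{v>0\}$. In particular a $\delta$-solution with $g=0$ solves \eqref{P}, and $\E(u)=E(u)$ for every $\delta$-solution.

\section{Refined Blow-up Analysis I: pointwise control}\label{sec:I}

\begin{proposition}\label{prop:bdry}
We have $m(x_0,r)\le Cr$ for all $x_0\in\partial\Omega$ and all $r$. Consequently $m(x,d(x)/2)\le Cd(x)$ in $\Omega$, and $|\nabla u|\le C$ on $\partial\Omega$.
\end{proposition}

\begin{proof}
Let $M_0$ be a large constant, and suppose that $m(x_0,r)>M_0r$. Since $\|\Phi\|_1=o(1)$, there is $R>r$ with $R=o(1)$ and $m(x_0,R)=M_0R$. By \eqref{low} and \eqref{basic},
\begin{equation}\label{vlow}
v\ge cM_0d\qquad\text{in }B_{x_0}(R)\cap\Omega .
\end{equation}
Let $z_0$ be the point of the exterior normal at distance $R/100$ from $x_0$. We consider
\[
|z-z_0|\le R/1000,\qquad d(z,\Omega)<\lambda\le3R/100,\qquad\Sigma=B_z(\lambda)\cap\Omega.
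\]
At the scale $R$ the boundary is almost flat. So for $x\in\Sigma$ the segment $[x,x^\lambda]$ lies in $B_{x_0}(R)\cap\Omega$, and $d(x^\lambda)\ge c\ell(x)$. The function $\ell^*=R((\lambda/|x-z|)^n-1)$ is comparable to $\ell$ in $\Sigma$, and $(\Delta+a_\lambda)\ell^*\le0$ because $R$ is small. By \eqref{vlow}, $w=v_\lambda-v-c_2M_0\ell^*$ is nonnegative on $\partial\Sigma$ for some fixed $c_2>0$.

Suppose that $v_\lambda\ge v$ in $\Sigma$. Then $(\Delta+a_\lambda)w\ge(a-a_\lambda)v\ge-C\ell\Phi/R$. Lemma \ref{lem:max} and \eqref{P1} give $w\ge-CM_0^{1/5}\ell$. If $M_0$ is large, it follows that $v_\lambda-v\ge\ell$ in $\Sigma$.

For $\lambda$ close to $d(z,\Omega)$ we do have $v_\lambda\ge v$, by \eqref{vlow}. By continuity this holds up to $\lambda=3R/100$. Hence $|\cdot-z|^\kappa v$ increases along the rays from $z$ in $B_z(3R/100)\cap\Omega$. Let $x\in B_{x_0}(R/1000)\cap\Omega$. Varying $z$, we find that $v\ge cv(x)$ on a subset of $B_{x_0}(R)$ of measure $cR^n$. So $v(x)\le CM_0R$. By the boundary gradient estimate, $v\le CM_0d$, and hence $\Phi\le CM_0d$, in $B_{x_0}(R/2000)\cap\Omega$. With \eqref{doub}, this gives $m(x_0,r)\le CM_0r$.
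\end{proof}

If $v(\xi)>0$, we write $U_\xi=U_{\xi,\mu_\xi}$, where $\mu_\xi$ is defined by $U_\xi(\xi)=v(\xi)$. We denote by $U_\xi(s)$ the value of $U_\xi$ on $\partial B_\xi(s)$.

\begin{proposition}\label{prop:balls}
There is a constant $M$ such that, for $\delta$ small, the set $\{v\ge Md\}$ is covered by finitely many disjoint balls $B_\xi(\rho_\xi)$ with the following properties:
\begin{equation}\label{ball}
\begin{gathered}
\nabla v(\xi)=0,\qquad \mu_\xi+\rho_\xi\le\frac{d(\xi)}{10},\qquad U_\xi(\rho_\xi)=\frac M4d(\xi),\\
\Big|\frac v{U_\xi}-1\Big|\le\frac1{10}\quad\text{in }B_\xi(3\rho_\xi).
\end{gathered}
\end{equation}
Moreover $\mu_\xi=o(\rho_\xi)$.
\end{proposition}

\begin{proof}
In Steps 1 to 3 we consider a sequence of $\delta$-solutions with $\delta\to0$, and points $x$ such that $v(x)/d(x)\to\infty$. We omit the index, pass freely to subsequences, and write $d_x=d(x)$, which tends to $0$.

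Let $M_1$ be a large constant. By Proposition \ref{prop:bdry} there is $r<d_x/2$ such that $m(x,r)=M_1d_x$. By \eqref{low}, \eqref{basic} and \eqref{P2},
\begin{equation}\label{loc}
v\ge\Phi/2\ge d_x\ \text{ in }B_x(r),\qquad P:=P(x,r)=o(d_x).
\end{equation}
We call \emph{peak} a sequence of critical points $\xi$ of $v$ such that $|\xi-x|+\mu_\xi=o(r)$ and $\tilde v:=\mu_\xi^\kappa v(\xi+\mu_\xi\cdot)\to U$ in $C^2_{loc}(\R^n)$. We use the usual selection argument, combined with \cite{CGS}: if $|y-x|+s=o(r)$ and $s^\kappa v(y)\to\infty$, then $B_y(s)$ contains a peak with $\mu_\xi=o(s)$.

For each fixed $\eps>0$, $r^\kappa v$ is unbounded in $B_x(\eps r)$. Otherwise Harnack's inequality would give $v(x)=O(d_x)$. So peaks exist. By \eqref{green} and \eqref{loc}, every peak satisfies $v\ge cU_\xi$ in $B_x(r)$.

\step1 Let $\xi$ be a peak, and write $\mu=\mu_\xi$. We claim that
\begin{equation}\label{harnack}
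\min_{\partial B_\xi(s)}v\le(1+o(1))U_\xi(s)+o(d_x)\qquad\text{if }\mu\ll s\le r/2 .
\end{equation}
Set $R=s/\mu$. We use spheres centred at $0$ with radii $\lambda\in[\frac12,2]$. In the annulus $\{\lambda<|y|<R\}$ we have
\[
\Delta\tilde v\ge-C_1\mu^2\tilde v,\qquad\Delta(\tilde v-\tilde v_\lambda)\ge\tilde v^p-\tilde v_\lambda^p-C_1\mu^2\tilde v,
\]
with $C_1=0$ if $n\ge6$. Let $\omega$ solve $\Delta\omega=C_1\mu^2\tilde v$ in the annulus, with zero boundary values. Scaling gives $\omega\le C\mu^\kappa P$ and $C_1\mu^2\le C\mu^\kappa P$. By the gradient estimate near the inner sphere, there is $\eps=C\mu^\kappa P$ such that
\[
\omega'=\omega-\eps\big(1-(\lambda/|y|)^{n-2}\big)
\]
satisfies $-\eps\le\omega'\le0$. Moreover $\omega'\to0$ in $C^1$ on bounded sets. The function $w=\tilde v-\tilde v_\lambda+\omega'$ vanishes on the inner sphere, and it is superharmonic whenever it is nonnegative.

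If \eqref{harnack} fails, then $\tilde v-\eps\ge(1+\eta)U$ on $\{|y|=R\}$ for some fixed $\eta>0$. On that sphere $\tilde v_\lambda=(\lambda^{n-2}+o(1))U$. So $w>0$ there for all $\lambda\le\bar\lambda$, where $\bar\lambda>1$ is fixed and close to $1$.

Take $\lambda=\frac12$ and $R_0$ large. Then $w\ge0$ for $|y|\le R_0$, by $C^1$ convergence. For $R_0\le|y|\le R$, the maximum principle applied to the superharmonic function $\tilde v+\omega'$ gives $\tilde v+\omega'\ge\frac34\alpha_n|y|^{2-n}\ge\tilde v_\lambda$. So $w\ge0$ in the whole annulus. By the strong maximum principle and Hopf's lemma, this persists up to $\lambda=\bar\lambda$. In the limit, $U\ge U_{0,\bar\lambda^2}$ for $|y|>\bar\lambda$, which is false. This proves \eqref{harnack}.

\step2 Taking $s=r/2$ in \eqref{harnack} and using \eqref{loc}, we get $U_\xi(r)\ge cd_x$. Also $U_\xi(r)\le Cm(x,r)$. So all peaks satisfy
\begin{equation}\label{comp}
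U_\xi(r)\asymp d_x ,
\end{equation}
and their scales $\mu_\xi$ are comparable. At distances $o(d_x)$, $G$ is equivalent to the fundamental solution of $\Delta$. Since $v\ge G\nu-Cd$, we obtain
\begin{equation}\label{below}
v\ge(1-o(1))U_\xi(s)\quad\text{on }\partial B_\xi(s)\qquad\text{if }\mu_\xi\ll s\ll r.
\end{equation}
Suppose that there is a second peak $\xi'$ with $|\xi'-\xi|\gg\mu_\xi$. Then for $|\xi'-\xi|\ll s\ll r$ the same argument gives $v\ge(1+c)U_\xi(s)$ on $\partial B_\xi(s)$, contradicting \eqref{harnack}. So there is no such peak. By the selection argument, $|y-\xi|^\kappa v(y)=O(1)$ whenever $|y-\xi|=o(r)$.

\step3 Let $\mu_\xi\ll s\ll r$. By Step 2, Harnack's inequality on annuli and \eqref{harnack}, the functions $v(\xi+s\cdot)/U_\xi(s)$ converge to a harmonic function in $\R^n\setminus\{0\}$. By \eqref{below} and \eqref{harnack}, the limit is at least $|y|^{2-n}$, with equality at some point. So it equals $|y|^{2-n}$. We have proved that
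\begin{equation}\label{ratio}
v/U_\xi\to1\quad\text{uniformly in }B_\xi(s),\qquad\text{for any }s=o(r).
\end{equation}

\step4 We claim that if $M$ is large and $\delta$ is small, then every $x$ with $v(x)\ge Md(x)$ lies in a ball satisfying \eqref{ball}. Otherwise, take a sequence of counterexamples with $M\to\infty$ and $\delta\to0$, and let $\xi$ be a peak. By \eqref{ratio}, $U_\xi(x)\ge Md(\xi)/2$. So the equation $U_\xi(\rho_\xi)=Md(\xi)/4$ defines a radius $\rho_\xi>|x-\xi|$, and $\rho_\xi=o(r)$ by \eqref{comp}. Then \eqref{ratio} gives \eqref{ball}, a contradiction.

We fix such an $M$. Since $\mu_\xi\le d(\xi)=o(1)$, we have $U_\xi(\xi)\gg U_\xi(\rho_\xi)$, that is $\mu_\xi=o(\rho_\xi)$. By \eqref{ball} and \cite{CGS}, $\mu_\xi^\kappa v(\xi+\mu_\xi\cdot)=U+o(1)$ in $C^2_{loc}(\R^n)$.

Suppose that two of the balls meet, with $\rho_{\xi'}\le\rho_\xi$. Then $\frac9{11}\le U_\xi/U_{\xi'}\le\frac{11}9$ in $B_{\xi'}(\rho_{\xi'})$. So $U_\xi$ has a local maximum in $B_{\xi'}(C\mu_{\xi'})$, which means that $\xi$ lies in this ball. As $v$ has only one critical point there, $\xi=\xi'$. Finally, the number of balls is finite, since each carries a fixed amount of $\int v^{2^*}$.
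\end{proof}

\section{Refined Blow-up Analysis II: the energy}\label{sec:II}

Let $j(u)$ be the number of balls in Proposition \ref{prop:balls}, and set
\[
e(u)=\E(u)-c_0-j(u)\beta .
\]
By \eqref{ball} and \eqref{P2}, each ball satisfies
\begin{equation}\label{Axi}
A_\xi:=\mu_\xi^\kappa d(\xi)\asymp d(\xi)^2\rho_\xi^{n-2}\asymp\int_{B_\xi(\rho_\xi)}v^p\,d(x)\,dx,\qquad P(\xi,\rho_\xi)=o(d(\xi)).
\end{equation}

\begin{proposition}\label{prop:energy}
There is $\delta_0>0$ such that every $\delta_0$-solution satisfies $|e(u)|<\beta/4$ and
\begin{equation}\label{excess}
cA-C\|g\|_\infty\le e(u)\le C(A+\|g\|_\infty).
\end{equation}
Moreover, among $\delta_0$-solutions, $\varrho(u)\to0$ as $A+\|g\|_\infty\to0$, and $u\in\M$ if $A=0$ and $g=0$.
\end{proposition}

\begin{proof}
\step1 We claim that
\begin{equation}\label{one}
\int_{B_\xi(\rho_\xi)}v^{2^*}=n\beta+o(A_\xi).
\end{equation}
We argue along a sequence with $\delta\to0$. Let $\mu=\mu_\xi$ and $R=\rho_\xi/\mu$, so that $R^{2-n}\asymp A_\xi$. In $B_0(R)$ set
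\[
\tilde v=\mu^\kappa v(\xi+\mu\cdot),\qquad\Lambda=\max|\tilde v-U|+A_\xi,\qquad w=(\tilde v-U)/\Lambda .
\]
Then $\Delta w=bw+\psi$, where $0\le b\le C(1+|y|)^{-4}$, $b\to pU^{p-1}$, and $\psi=-\mu^2a(\xi+\mu\cdot)\tilde v/\Lambda$. Both $|\psi|$ and its Newtonian potential are bounded by $C\mu^\kappa P(\xi,\rho_\xi)/A_\xi=o(1)$. Since $|w|\le1$, $w(0)=0$ and $\nabla w(0)=0$, we get $w\to0$ locally uniformly. Green's formula gives
\[
|w(x)|\le C\frac{A_\xi}\Lambda+C\int_{B_0(R)}\frac{|w(y)|\,dy}{|x-y|^{n-2}(1+|y|)^4}+o(1)= C\frac{A_\xi}\Lambda+o(1),
\]
uniformly in $x$. Hence $\Lambda\le CA_\xi$, and $|\tilde v^{2^*}-U^{2^*}|\le CA_\xi U^p|w|$. Dominated convergence and $\int_{|y|>R}U^{2^*}=O(R^{-n})$ now give \eqref{one}.

By \eqref{Axi} we have $\sum A_\xi\le CA$, and outside the balls $v^{2^*}\le Mv^pd$. Therefore
\begin{equation}\label{neg}
-o(A)\le\frac1n\int_\Omega v^{2^*}-j(u)\beta\le CA .
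\end{equation}

\step2 We turn to the positive part. By \eqref{basic}, $y=\Pi u$ is close to $Y_0$, and $w=u-u_y\in Y^\perp$ satisfies $\|w\|_q=o(1)$. With $L=\Delta+a-f'(u_y)$, equation \eqref{Pg} becomes
\begin{equation}\label{lin}
Lw+\nabla\phi(y)=N-\nu+g,\qquad N=f(u)-f(u_y)-f'(u_y)w .
\end{equation}
Since $q<\min(p,2)$, we have $|N|\le C|w|^q$.

The operator $L$ is uniformly coercive on $Y^\perp$, and the conjugate exponent $q'$ exceeds $n$. So for $\psi\in L^{q'}$ there is $\varphi\in Y^\perp$ with $L\varphi-\psi\in Y$ and $|\varphi|\le C\|\psi\|_{q'}d$. Testing \eqref{lin} with $\varphi$ gives $\|w\|_q\le C(\|w\|_q^q+A')$, where $A'=A+\|g\|_\infty$. We absorb the first term, and then test \eqref{lin} with the elements of $Y$. This gives
\begin{equation}\label{small}
\|w\|_q+|\nabla\phi(y)|\le CA'.
\end{equation}
The last assertion of the proposition follows from \eqref{small} and Lemma \ref{lem:red}(2). We also get $\phi(y)=c_0+o(A')$.

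Now $Lu_y=\nabla\phi(y)-(p-1)u_y^p$. So testing \eqref{lin} with $u_y$ yields
\[
(p-1)\int u_y^pw=\int u_y\nabla\phi(y)+\int\nu u_y+O(\|g\|_\infty)+o(A).
\]
We have $(u^+)^{2^*}=2^*F(u)=u_y^{2^*}+2^*u_y^pw+O(|w|^q)$ and $2^*/n=(p-1)/2$. Moreover $\phi(y)=\frac1n\int u_y^{2^*}+\frac12\int u_y\nabla\phi(y)$. Hence
\begin{equation}\label{pos}
\frac1n\int(u^+)^{2^*}=c_0+\frac12\int\nu u_y+O(\|g\|_\infty)+o(A).
\end{equation}
Finally, $\E(u)=\frac1n\int|u|^{2^*}+O(\|g\|_\infty)$ by \eqref{Pg}, and $\int\nu u_y\asymp A$. Adding \eqref{neg} and \eqref{pos} gives \eqref{excess}. Since $A'=o(1)$, we also get $|e(u)|<\beta/4$.
\end{proof}

\begin{proposition}\label{prop:many}
Let $u_i$ be sign-changing $\delta_i$-solutions with $g=0$ and $\delta_i\to0$. Then $j(u_i)\to\infty$.
\end{proposition}

\begin{proof}
We omit the index. Sobolev's inequality gives $\int v^{2^*}\ge c$, so $j(u)\ge1$ by \eqref{neg}. Suppose that $j(u)$ is bounded along a subsequence. Let $B_\xi(\rho)$ be the ball with the largest radius. We distinguish two cases, up to a subsequence. If $\rho=o(d(\xi))$, let $x_0=\xi$. If $\rho\asymp d(\xi)$, let $x_0$ be the boundary point closest to $\xi$. Set $\tilde u=u(x_0+\rho\cdot)/d(\xi)$. Up to a rotation, the rescaled domains converge to $\R^n$ in the first case and to $\{x_1>0\}$ in the second.

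The part of $\nu$ that lies outside the balls tends to $0$ uniformly, so its contribution to $\Phi(x)$ is $o(d(x))$. By \eqref{green} and \eqref{Axi}, a ball at distance $D\gg\rho$ from $x$ contributes at most $C(\rho/D)^{n-2}d(x)=o(d(x))$. After rescaling, the remaining part of $\nu$ converges to a measure with compact support, which has positive mass in the interior of the limit domain. Therefore, outside a compact set, $\tilde u$ converges in $C^1_{loc}$, up to the boundary, to a harmonic function of the form
\[
b_0-b_1|x|^{2-n}+O(|x|^{1-n})\qquad\text{or}\qquad b_0x_1-b_1x_1|x|^{-n}+O(|x|^{-n}),
\]
with $b_0,b_1>0$.

We write the Pohozaev identity for $u$ in $B_{x_0}(R\rho)\cap\Omega$, centred at $x_0$, for $R$ large and fixed. We divide it by $d(\xi)^2\rho^{n-2}$. The volume term is bounded by $C\int(|a|+|\nabla a|)u^2$. A ball $B_{\xi'}(\rho_{\xi'})$ contributes at most $C\mu_{\xi'}^\kappa P(\xi',\rho_{\xi'})=o(A_{\xi'})$ to this integral, and $|u|\le Cd$ outside the balls. So the volume term disappears in the limit. So does the term on $\partial\Omega$, where $|\nabla u|\le C$ and the normal component of $x-x_0$ is $O(\rho^2)$. Hence the limit $w$ of $\tilde u$ satisfies
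\[
\int_{|x|=R}\Big(\frac R2|\nabla w|^2-(R\,\partial_rw+\kappa w)\,\partial_rw\Big)=0,
\]
the integral being taken over the sphere or the half-sphere. As $R\to\infty$, the left-hand side tends to a nonzero multiple of $b_0b_1$. This is a contradiction.
\end{proof}

\section{Test functions and a lower bound}\label{sec:test}

\subsection{Many bubbles in a collar}
Fix a connected component $\Gamma_0$ of $\partial\Omega$, and let $\tau\in(0,t/2)$. Let $\mathcal C$ be the component of $\Omega_{2\tau}$ adjacent to $\Gamma_0$, and let $\Gamma=\mathcal C\cap\{d=\tau\}$. For $x\in\Gamma$ and $\mu\le\tau/2$, define $W_{x,\mu}$ by
\[
(\Delta+a)W_{x,\mu}=U_{x,\mu}^p\mathbf 1_{B_x(\tau/2)}\ \text{ in }\mathcal C,\qquad W_{x,\mu}=0\ \text{ outside }\mathcal C .
\]
We consider the functions
\begin{equation}\label{w}
w=\sum_{j=1}^ks_jW_{x_j,\mu},\qquad x_j\in\Gamma,\quad s_j\ge0 .
\end{equation}
The points $x_j$ need not be distinct.

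\begin{lemma}\label{lem:test}
There are $\mu_1,C>0$, depending on $\tau$, and for each large $k$ a number $T_k>1$, such that the following hold for $\mu\le\mu_1$.
\begin{enumerate}
\item $E(w)\le k\beta+Ck^{-1/2}$.
\item $E(w)\le k\beta-\beta/2$ if $\mu=\mu_1$, or if $s_j\in\{0,T_k\}$ for some $j$.
\item For fixed $k$, $E(w)\le k\beta+o(1)$ as $\mu\to0$. Along any sequence with $\mu\to0$ and $E(w)\to k\beta$, we have $\|w^{2^*}-\sum_jU_{x_j,\mu}^{2^*}\|_1\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U_j=U_{x_j,\mu}$, $W_j=W_{x_j,\mu}$, $B_j=B_{x_j}(\tau/2)$ and $\varsigma=\mu^{n-2}$. Set
\[
V_j=U_j^p\mathbf 1_{B_j}/W_j,\qquad\theta_j=s_jW_j/w .
\]
By \eqref{green} in $\mathcal C$, we have $W_j\asymp U_j$ on $\mathcal C\cap\{|d-\tau|\le\tau/2\}$. Moreover $|W_j-U_j|$ is bounded in $\mathcal C$ by $C\mu^\kappa$ plus $C$ times the Newtonian potential of $|a|U_j\mathbf 1_{\mathcal C}$. Hence
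\begin{equation}\label{V}
\int\big|V_j^{n/2}-U_j^{2^*}\big|\le C\varsigma+C\int_{\mathcal C}|a|U_j^2\le C\varsigma^{3/5}.
\end{equation}
Here we used that $\int_{\mathcal C}U_j^2$ is $O(\mu)$, $O(\mu^2|\log\mu|)$, $O(\mu^2)$ for $n=3,4,5$ respectively.

Since $\|w\|^2=\sum_j\int\theta_jV_jw^2$ and $\sum_j\theta_j=1$, we have
\begin{equation}\label{young}
E(w)=\frac1n\sum_j\int V_j^{n/2}-\frac1n\sum_j\int(1-\theta_j)V_j^{n/2}-\sum_j\int\theta_jQ(V_j,w),
\end{equation}
where $Q(V,w)=\frac1nV^{n/2}+\frac1{2^*}w^{2^*}-\frac12Vw^2$. By Young's inequality $Q\ge0$, with equality only if $w^{2^*}=V^{n/2}$. By homogeneity, for every $\eps>0$,
\begin{equation}\label{Q}
|w^{2^*}-V^{n/2}|\le\eps V^{n/2}+C_\eps Q(V,w).
\end{equation}
Assertion (3) follows from \eqref{V}, \eqref{young} and \eqref{Q}.

For at least $k/3$ indices $j$, there are at least $k/3$ indices $l\ne j$ with $s_l\ge s_j$. On $B_{x_j}(\mu)$ we have $W_l\ge c\varsigma W_j$. So for these $j$ we have $1-\theta_j\ge c\min(1,k\varsigma)$ on $B_{x_j}(\mu)$. Thus
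\[
E(w)\le k\beta+Ck\varsigma^{3/5}-ck\min(1,k\varsigma).
\]
Choose $\mu_1$ so that $C\varsigma^{3/5}\le c/2$ for $\mu\le\mu_1$. Maximizing in $\varsigma$ gives (1). For large $k$ we also get (2) when $\mu=\mu_1$. If some $s_j=0$, we apply (1) with $k-1$ in place of $k$. Finally, \eqref{young} and \eqref{Q} give $E(w)\le Ck-c\max_js_j^{2^*}$, which provides $T_k$.
\end{proof}

\subsection{A lower bound near the critical points at infinity}
Here $k$ is fixed, and constants may depend on it. For $u\in H$ we set
\[
\dd(u)=\min_{u_0\in\M}\|u-u_0\|_2+\min_{x_1,\dots,x_k\in\overline{\Omega_t}}\Big\|(u^-)^{2^*}dx-n\beta\sum_{j=1}^k\delta_{x_j}\Big\|_{C^1(\overline\Omega)^*}.
\]
This function is Lipschitz on $\{\dd\le1\}$.

Choose distinct points $y_1,\dots,y_k\in\Gamma_0$, and let $L_j$ be the closed inner normal segment of length $t$ issued from $y_j$. Choose smooth functions $\zeta_0,\dots,\zeta_k\ge0$ on $\overline\Omega$ with $\sum_{j=0}^k\zeta_j^2=1$. We require that $\zeta_1,\dots,\zeta_k$ be supported in thin disjoint neighbourhoods of $L_1,\dots,L_k$, and that $\zeta_j=1$ near $L_j$. Let $\psi_j$ be a chart of $\Gamma_0$ with $\psi_j(y_j)=0$, extended to be constant along the normals. We define $\Theta:H\to\R^{nk}$ by
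\[
\Theta(u)=\Big(\int(\zeta_ju^-)^{2^*}-n\beta,\ \int(\zeta_ju^-)^{2^*}\psi_j\Big)_{1\le j\le k}.
\]

We use two bounds for the deficit $D(w)=\|\nabla w\|_2^2-K(n,0)^{-1}\|w\|_{2^*}^2$. By Bianchi--Egnell \cite{BE},
\begin{equation}\label{BE}
D(w)\ge c\inf_{b,\xi,\mu}\|w-bU_{\xi,\mu}\|_{L^{2^*}(\R^n)}^2 .
\end{equation}
By Brezis--Nirenberg \cite{BN} and Brezis--Lieb \cite{BL}, if $w$ vanishes outside a set $S$ and $1\le l<\frac n{n-2}$, then
\begin{equation}\label{BL}
D(w)\ge c_l\,|S|^{2/2^*-2/l}\|w\|_l^2 .
\end{equation}

\begin{lemma}\label{lem:lower}
If $\dd(u)$ is small enough, then $\Pi u^+\in O$. If moreover $\Theta(u)=0$, then
\[
\E(u)\ge\phi(\Pi u^+)+k\beta .
\]
\end{lemma}

\begin{proof}
The first assertion is clear. In this proof $o(1)$ refers to $\dd(u)\to0$. Set $v=u^-$, $v_j=\zeta_jv$, $y=\Pi u^+$, $S=\{u<0\}$ and $\mathcal R=\supp\zeta_0$. Then $|S|=o(1)$.

Let $n\beta\sum\delta_{x_j}$ be a limit of the measures $v^{2^*}dx$. Since $\Theta(u)=0$, the support of each $\zeta_j$, $j\ge1$, contains at least one of the $k$ points, hence exactly one. This point lies on $L_j$. In particular $\int_{\mathcal R}v^{2^*}=o(1)$.

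By \eqref{convex}, Hardy's inequality and Lemma \ref{lem:red}(1),
\[
I(u^+)\ge\phi(y)+c\int_S\frac{u_y^2}{d^2}\ge\phi(y)+c|S| .
\]
For the negative part we have
\[
\|v\|^2\ge\sum_{j=0}^k\|v_j\|^2-C\int_{\mathcal R}v^2,\qquad
\int v^{2^*}\le kn\beta+C\int\zeta_0^2v^{2^*}\le kn\beta+o(1)\|v_0\|^2 .
\]
Also $\|\nabla v_j\|_2^2=n\beta+D(v_j)$ for $j\ge1$. With $D_*=\|v_0\|^2+\sum_{j\ge1}D(v_j)$, we obtain
\begin{equation}\label{lb}
\E(u)\ge\phi(y)+k\beta+c|S|+\frac14D_*-C\int_{\mathcal R}v^2-\sum_{j\ge1}\int|a|v_j^2 .
\end{equation}
It remains to absorb the last two terms.

We claim that $\|v_j\|_{L^{2^*}(\mathcal R)}^2\le CD(v_j)$ for $j\ge1$. We may assume that $D(v_j)$ is small. By \eqref{BE} there is a function $bU_{\xi,\mu}$ within $CD(v_j)^{1/2}$ of $v_j$. Its centre is close to $L_j$, hence at a fixed distance from $\mathcal R$. So its $L^{2^*}$ norm on $\mathcal R$ is at most $C$ times its norm on $\R^n\setminus\Omega$, where $v_j=0$. The claim follows. By H\"older's inequality, $\int_{\mathcal R}v^2\le C|S|^{2/n}D_*$.

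The last term of \eqref{lb} vanishes if $n\ge6$. If $n\le5$, we may take $\frac1l=\frac1{2^*}+\frac8{5n}$ in \eqref{BL}. Interpolating between $L^l$ and $L^{2^*}$, and using $\frac2n>\frac38$, we get
\[
\|v_j\|_2^2\le C|S|^{2/n}D(v_j)^{5/8}=o(1)\,(|S|+D_*).
\]
This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec:proof}

\step1 We choose the parameters. Let $\delta=\delta_0$ be as in Proposition \ref{prop:energy}, and small enough for Proposition \ref{prop:barrier} to give $\nu=v^p$. Pick finitely many $\bar u_l\in\M$ such that the $\bar u_l^p$ form a $\delta/4$-net of $\{u_0^p:u_0\in\M\}$ in $L^2$. Pick a smooth function $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,3\delta/4]$ and to $1$ on $[\delta,\infty)$. Set
\[
\chi(u)=\prod_l\chi_0\big(\|f(u)-\bar u_l^p\|_2\big).
\]
Then $\chi\in C^1(H)$, $\chi=0$ where $\varrho\le\delta/2$, and $\chi=1$ where $\varrho\ge\delta$. The derivative $\chi'(u)$ is a function that vanishes on $\{u\le0\}$ and is bounded by a constant $C_\chi$. Both $\chi$ and $\chi'$ are continuous for the $L^2$ topology.

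By Proposition \ref{prop:energy} we can fix $0<\theta_0\le\delta/C_\chi$ and $0<\eta_0<\min(\theta_0,\beta/4)$ such that
\begin{equation}\label{gap}
\varrho(u)<\delta/2\ \text{ for every $\delta$-solution with }\|g\|_\infty\le C_\chi\theta_0\text{ and }e(u)\le\eta_0 .
\end{equation}
By Lemma \ref{lem:red}(3), $\alpha$ is represented by a relative cycle $Z$ in $O^-\cup Y_0$ on which $\varrho(u_y)\le\delta/4$. We decrease $\eta_0$ so that $\phi\le c_0-2\eta_0$ on $\partial Z$.

\smallskip\noindent\emph{Claim. For each $\eta\in(0,\eta_0]$ there is a sign-changing $\delta$-solution with $g=0$ and $e(u)\le\eta$.}

\smallskip\noindent The claim implies the theorem. Indeed, letting $\eta\to0$ gives solutions $u_i$ of \eqref{P}. By Proposition \ref{prop:energy}, $0<e(u_i)\to0$ and $\varrho(u_i)\to0$. By Proposition \ref{prop:many}, $j(u_i)\to\infty$. By Proposition \ref{prop:barrier}, a subsequence converges in $C^1_{loc}(\Omega)$ to some $u_0\in\M$. Since $u_i<T$, we have $\|u_i^+\|^2=\int(u_i^+)^{2^*}\to\|u_0\|^2$, so $u_i^+\to u_0$ in $H$.

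We now assume that the claim fails for some $\eta$.

\step2 We construct a cycle, and a homotopy of low energy that kills it. Choose $\sigma>0$ such that
\[
I((u_y-s)^+)\le\phi(y)+\eta/4,\qquad\varrho((u_y-s)^+)\le\delta/3\qquad\text{for }y\in Z,\ 0\le s\le\sigma .
\]
Choose $\tau<t/2$ such that $u_y\le\sigma$ in $\Omega_{2\tau}$ for $y\in Z$. Then choose $k$ so large that Lemma \ref{lem:test} applies and $Ck^{-1/2}\le\eta/4$. Set
\[
c_*=c_0+k\beta,\qquad\E^-=\{\E<c_*\},\qquad\mathcal W=\{\E+\theta_0\chi<c_*+\eta\}.
\]
Let $X$ be the $k$-th symmetric product of $\Gamma\times[0,T_k]$, and let $\partial X$ be the subset where some $s_j\in\{0,T_k\}$. The polyhedron $X\setminus\partial X$ is a manifold of dimension $nk$ outside a set of codimension $n$. So $(X,\partial X)$ has a fundamental class modulo $2$. With $w$ as in \eqref{w}, we define
\[
\Xi_{s,\mu}:Z\times X\to H,\qquad\Xi_{s,\mu}=(u_y-s)^+-w .
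\]
As $\mu\to0$, $w$ tends to $0$ weakly in $H$ and strongly in $L^p\cap L^2$. Hence, uniformly in the other parameters,
\begin{equation}\label{split}
\E(\Xi_{s,\mu})=I((u_y-s)^+)+E(w)+o(1).
\end{equation}
For $s=\sigma$ the two terms of $\Xi_{s,\mu}$ have disjoint supports, and \eqref{split} holds with no remainder for every $\mu$.

Let $\mu_0$ be small. We deform $\Xi_{0,\mu_0}$ first into $\Xi_{\sigma,\mu_0}$, and then into $\Xi_{\sigma,\mu_1}$. By Lemma \ref{lem:test}, this homotopy takes its values in $\{\E<c_*+\eta,\ \chi=0\}$. It keeps $\partial(Z\times X)$ in $\E^-$, and it ends in $\E^-$. Therefore
\begin{equation}\label{null}
\text{the relative cycle $\Xi_{0,\mu_0}$ is a boundary in }(\mathcal W,\mathcal W\cap\E^-).
\end{equation}
Moreover, by \eqref{split} and Lemma \ref{lem:test}(3), as $\mu_0\to0$,
\begin{equation}\label{top}
\max\E(\Xi_{0,\mu_0})\le c_*+o(1),\qquad \dd(\Xi_{0,\mu_0})+d(y,Y_0)=o(1)\ \text{ where }\E(\Xi_{0,\mu_0})\ge c_* .
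\end{equation}

\step3 We describe the Palais--Smale sequences. Let
\[
\mathfrak s(u)=\min_{0\le\theta\le\theta_0}\|\E'(u)+\theta\chi'(u)\|_{H'} .
\]
We claim that, for any sequence $(u_i)$ in $\mathcal W$,
\begin{equation}\label{PS}
\liminf\E(u_i)\ge c_*\ \text{ and }\ \mathfrak s(u_i)\to0\quad\Longrightarrow\quad\E(u_i)\to c_*\ \text{ and }\ \dd(u_i)\to0 .
\end{equation}
Since $f$ and $\chi'$ are bounded, $(u_i)$ is bounded in $H$. Up to a subsequence, it converges weakly to a solution $u$ of \eqref{Pg} with $g=-\theta\chi'(u)$ and $\theta\in[0,\theta_0]$. We have $\chi(u)\le\eta/\theta_0<1$, so $u$ is a $\delta$-solution.

The differences $w_i=u-u_i$ satisfy $\Delta w_i=\mathbf 1_{\Omega_t}(w_i^+)^p+o(1)$ in $H'$, and we apply Struwe's decomposition \cite{St}. Its proof is unchanged, except for one more limit problem at the interface $\{d=t\}$, namely $\Delta w=\mathbf 1_{\{x_1>0\}}(w^+)^p$ in $\R^n$. A solution with finite energy is nonnegative and superharmonic. Multiplying by $\partial_1w$ shows that it vanishes on $\{x_1=0\}$, so it is trivial. The Dirichlet problem in a half-space has no nontrivial solution either. All the profiles are therefore standard bubbles, and for some $l\ge0$ and $x_1,\dots,x_l\in\overline{\Omega_t}$,
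\[
\E(u_i)\to\E(u)+l\beta,\qquad(u_i^-)^{2^*}dx\rightharpoonup(u^-)^{2^*}dx+n\beta\sum_{j=1}^l\delta_{x_j}.
\]
The limit of $\E(u_i)$ lies in $[c_*,c_*+\eta]$, and $|e(u)|<\beta/4$. Hence $j(u)+l=k$ and $0\le e(u)\le\eta$. By \eqref{gap}, $\chi$ vanishes near $u$, so $g=0$. Since the claim of Step 1 fails, $u\ge0$. By Proposition \ref{prop:energy}, $u\in\M$. Thus $l=k$, and \eqref{PS} is proved.

\step4 Fix $r>0$ so small that Lemma \ref{lem:lower} applies in $\mathcal U=\{\dd<3r\}$. We claim that, for $\mu_0$ small,
\begin{equation}\label{null2}
[\Xi_{0,\mu_0}]=0\quad\text{in }H_*(\mathcal U\cup\E^-,\E^-).
\end{equation}
Let $\mathfrak g$ be the element of least norm of the segment $[\nabla\E,\nabla\E+\theta_0\nabla\chi]$. Its scalar product with each end point is at least $\|\mathfrak g\|^2=\mathfrak s^2$. A partition of unity then gives a locally Lipschitz vector field on $\{\mathfrak s>0\}$, of norm at most $1$, along which both $\E$ and $\E+\theta_0\chi$ decrease at rate at least $\mathfrak s/2$.

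By \eqref{PS}, $\mathfrak s$ is bounded away from $0$ on $\mathcal W\cap\{\E\ge c_*,\ \dd\ge2r\}$. So there is $\eta'>0$ such that a trajectory loses more than $\eta'$ in energy if it goes from $\{\dd=2r\}$ to $\{\dd=3r\}$ inside this set. Again by \eqref{PS}, $\mathfrak s$ is bounded away from $0$ on $\mathcal W\cap\{\E\ge c_*+\eta'\}$. We multiply the field by a cut-off function of $\mathfrak s$ that vanishes near $\mathfrak s=0$ and equals $1$ on both sets. The resulting flow is global and preserves $\mathcal W$.

A trajectory that starts in $\mathcal W\cap\{\E\le c_*+\eta',\ \dd\le2r\}$ remains in $\mathcal U\cup\E^-$. Every trajectory in $\mathcal W$ reaches this set, or $\E^-$, within a uniformly bounded time. So the flow carries the chain given by \eqref{null} into $\mathcal U\cup\E^-$. By \eqref{top}, it keeps $\Xi_{0,\mu_0}$ in $\mathcal U\cup\E^-$ at all times. This proves \eqref{null2}.

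\step5 We show that \eqref{null2} is false. Set
\[
\Psi(u)=(\Pi u^+,\Theta(u)),\qquad\mathcal Y=(O^-\times\R^{nk})\cup\big(O\times(\R^{nk}\setminus\{0\})\big).
\]
By Lemma \ref{lem:lower}, $\Psi$ maps $(\mathcal U,\mathcal U\cap\E^-)$ into $(O\times\R^{nk},\mathcal Y)$. Excision and the K\"unneth formula give a homomorphism
\[
H_*(\mathcal U\cup\E^-,\E^-)\cong H_*(\mathcal U,\mathcal U\cap\E^-)\longrightarrow H_*(O\times\R^{nk},\mathcal Y)\cong H_{*-nk}(O,O^-).
\]
The image of $[\Xi_{0,\mu_0}]$ depends only on the restriction of $\Psi\circ\Xi_{0,\mu_0}$ to a neighbourhood of the set of parameters
\[
\mathcal S_{\mu_0}=\{\E(\Xi_{0,\mu_0})\ge c_*,\ \Psi(\Xi_{0,\mu_0})\notin\mathcal Y\}.
\]
Let $\bar x\in X$ be the configuration given by $\{x_j\}=L_j\cap\Gamma$ and $s_j=1$. Let $\mathcal B$ be a small closed ball around $\bar x$. Let $Z'$ be the sum of those simplices of a fine subdivision of $Z$ that meet $Y_0$. It also represents $\alpha$. For $\mu_0$ small we have $\Xi_{0,\mu_0}(Z'\times\mathcal B)\subset\mathcal U$.

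By \eqref{top} and Lemma \ref{lem:test}(3), as $\mu_0\to0$ the parameters in $\mathcal S_{\mu_0}$ satisfy $y\to Y_0$, and the negative part of $\Xi_{0,\mu_0}$ concentrates with mass $n\beta$ at each $x_j$. As in the proof of Lemma \ref{lem:lower}, the condition $\Theta=0$ forces $x_j\to L_j\cap\Gamma$, after relabelling. When the $x_j$ are near these points, we have, uniformly,
\begin{equation}\label{limit}
\Psi\circ\Xi_{0,\mu_0}\longrightarrow\Big(y,\ n\beta\big(s_j^{2^*}-1,\ s_j^{2^*}\psi_j(x_j)\big)_{1\le j\le k}\Big).
\end{equation}
Hence $s_j\to1$ on $\mathcal S_{\mu_0}$, and $Z'\times\mathcal B$ is a neighbourhood of $\mathcal S_{\mu_0}$ for $\mu_0$ small.

The second component of the limit \eqref{limit} is a homeomorphism of $\mathcal B$ onto a neighbourhood of $0$. The limit map therefore sends $\partial(Z'\times\mathcal B)$ into a compact subset of the open set $\mathcal Y$, and its class is $\alpha$. By uniform convergence, the image of $[\Xi_{0,\mu_0}]$ is also $\alpha$ when $\mu_0$ is small. Since $\alpha\ne0$, this contradicts \eqref{null2}. The claim of Step 1 follows, and Theorem \ref{th:2} is proved. \qed

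\end{document}
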